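\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\vbl}{\mathrm{vbl}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\diag}{\mathrm{diag}}

\begin{document}

\title{A deterministic Lov\'asz Local Lemma\\ without loss in the exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the Lov\'asz Local Lemma, a $k$-CNF formula is satisfiable if each variable occurs in at most $2^k/(ek)$ clauses, and the randomized method of Moser \cite{Mos09} and Moser and Tardos \cite{MT10} finds a solution efficiently. Its derandomization takes polynomial time only for constant $k$. For growing $k$, the best bound known for deterministic polynomial time has been $2^{(1-\varepsilon)k}$ with $\varepsilon>0$ fixed, due to Chandrasekaran, Goyal and Haeupler \cite{CGH13}. We give a deterministic algorithm that allows $2^{k-5}/k^2$ occurrences and whose running time is a fixed polynomial in the size of the formula. This is within a factor $O(k)$ of the point at which unsatisfiable formulas appear. The result extends to general events over independent variables and to an asymmetric criterion. The algorithm neither resamples nor enumerates witnesses. It moves weights on the values of the variables so as to decrease a potential, which a trace inequality shows to have no fractional local minima. As a consequence, we also reach Shearer's optimal criterion, with any fixed multiplicative slack, in a time that is a function of the local parameters times a fixed polynomial.
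\end{abstract}

\section{Introduction}

We work with $n$ independent random \emph{variables}. Each variable $x$ has a finite domain $D_x$ and takes the value $a\in D_x$ with a given rational probability $z_{x,a}$. An \emph{event} $A$ consists of a non-empty set $\vbl(A)$ of variables and a set of assignments to them, on which $A$ is said to \emph{occur}. An \emph{instance} is a family $\mathcal{A}$ of $m$ events, and a \emph{solution} is an assignment to all variables on which no event occurs.

Three parameters describe the local structure. Every event has at most $k$ variables. Every variable belongs to at most $\Delta$ events. Every event shares variables with at most $d$ events, itself included. The least such numbers satisfy $\Delta\le d\le k\Delta$. A $k$-CNF formula, whose clauses have exactly $k$ distinct variables, is an instance over unbiased bits with one event of probability $2^{-k}$ for each clause.

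We assume throughout that the probability of an event under any given rational product distribution can be computed in polynomial time. This is true of clauses, and more generally of events given by a list of assignments, a decision tree or a read-once branching program.

\begin{theorem}[Local Lemma \cite{EL75,Spe77}]
If every event has probability at most $p$ and $epd\le 1$, then a solution exists. In particular, $epk\Delta\le1$ suffices.
\end{theorem}

Beck \cite{Bec91} was the first to find solutions efficiently, for $d=O(2^{k/48})$. Moser \cite{Mos09} reached $d\le 2^{k-5}$ by a randomized algorithm, and Moser and Tardos \cite{MT10} matched the Local Lemma itself. Both papers derandomize their algorithms by listing all witnesses of logarithmic size, which takes polynomial time only when $d$ is constant.

Chandrasekaran, Goyal and Haeupler \cite{CGH13} allowed $d$ to grow, at the price of a loss in the exponent. They need a condition of the form $epd^{1+\varepsilon}\le1$ and spend time $m^{O(1/\varepsilon)}$. Harris \cite{Har22} extended this to Shearer's criterion, with the same kind of loss. Harvey, Srivastava and Vondr\'ak \cite{HSV18} avoid the loss by rounding a product distribution under the guidance of the independence polynomial, but their running time is only subexponential. See \cite[Section 1.5]{MiT26} for a recent account of the gap between the randomized and the deterministic results. We show that no loss in the exponent is needed.

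\begin{theorem}\label{thmsat}
There is a deterministic algorithm which, given a $k$-CNF formula in which every variable occurs in at most $2^{k-5}/k^2$ clauses, finds a satisfying assignment. Its running time is bounded by a polynomial in the size of the formula that does not depend on $k$.
\end{theorem}

For such formulas, the time bound of \cite{CGH13} is $m^{O(k/\log k)}$. Theorem \ref{thmsat} is a special case of our main result.

\begin{theorem}\label{thmmain}
Suppose that we are given an instance and rational numbers $\lambda_x\in(0,1]$ such that, for every variable $x$,
\begin{equation}\label{eqcrit}
\sum_{A:\;x\in\vbl(A)}\Pr[A]\prod_{x'\in\vbl(A)}(1+\lambda_{x'})\;\le\;\frac{\lambda_x^2}{16}.
\end{equation}
Then a solution can be found in deterministic polynomial time. In particular, this is so if every event has probability at most $p$ and $32\,pk^2\Delta\le1$.
\end{theorem}

The last sentence follows by taking $\lambda_x=\min\{1,2/k\}$, as $e^2<8$. With $\lambda_x$ on the right-hand side, (\ref{eqcrit}) would be a familiar form of the Local Lemma (compare the bound by variables in \cite{Har22}). The square is what we pay for determinism.

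Because this price depends on $k$ and not on $d$, Theorem \ref{thmmain} can be applied to the witnesses of the resampling algorithm. For $q\in\mathbb{R}_{\ge0}^{\mathcal{A}}$ let
\[
Z(q):=\sum_I\prod_{A\in I}(-q_A),
\]
where $I$ ranges over the sets of events with pairwise disjoint variables. The vector $q$ satisfies \emph{Shearer's criterion} if $Z(q')>0$ for all $0\le q'\le q$. This is the best possible criterion in terms of the dependency graph for general probability spaces, and it holds whenever all $q_A\le1/(ed)$ \cite{She85,SS05}.

\begin{theorem}\label{thmshearer}
Suppose that we are given an instance, a rational $\varepsilon\in(0,1]$ and positive rationals $p_A\ge\Pr[A]$ such that $(1+\varepsilon)p$ satisfies Shearer's criterion. Then a solution can be found deterministically in time $(2d)^{O(r)}$ times a fixed polynomial in the input size, where
\[
r=O\Big(\frac1\varepsilon\log\frac{2dk}{\varepsilon\,p_{\min}}\Big),\qquad p_{\min}:=\min_A p_A .
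\]
\end{theorem}

For $k$-CNF formulas with $(1+\varepsilon)ed\le2^k$ and fixed $\varepsilon$, the time is $2^{O(k^2)}\mathrm{poly}(m)$. This is polynomial up to $k=O(\sqrt{\log m})$, whereas in \cite{Mos09,MT10,CGH13} the exponent of $m$ grows with $k$.

We do not obtain the full Local Lemma in deterministic polynomial time. The true threshold for the number of occurrences is $(2/e+o(1))2^k/k$ \cite{GST16}, so Theorem \ref{thmsat} misses it by a factor $O(k)$. If only $d$ is known, the factor is $O(k^2)$. For general events, Theorem \ref{thmmain} improves on \cite{CGH13} when $k=d^{o(1)}$, but not when $k$ is a power of $d$.

Keeping a feasible fractional solution of the Local Lemma is the idea of \cite{HSV18}. Our way of moving it comes from discrepancy theory. Comparing the number of constraints with the dimension goes back to Beck and Fiala \cite{BF81}, and barrier potentials are used by Bansal, Laddha and Vempala \cite{BLV22} and by Pesenti and Vladu \cite{PV23}. Closest in spirit are the algorithms of Ezeunala and Jiang \cite{EJ26} and Kathuria \cite{Kat26} for the Kadison--Singer problem. In particular, \cite{EJ26} also argues that a small gradient forces a negative eigenvalue. Our contribution is the potential of Section \ref{secalg} and the inequality of Section \ref{seccap}.

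Sections \ref{secalg} to \ref{secdesc} prove Theorem \ref{thmmain} without using any form of the Local Lemma. Section \ref{secshearer} proves Theorem \ref{thmshearer}.

\section{A deterministic algorithm based on weighted values}\label{secalg}

We give the values of each variable weights that add up to slightly more than one. This surplus buys the variable a capacity, which must always exceed a fixed multiple of the total weight of the events containing it. We move the weights in small steps, discard a value when its weight nears zero and choose it when its weight nears one.

Let $M:=\sum_x|D_x|$. A \emph{weighting} $y$ consists of a vector $y_x\in\mathbb{R}_{\ge0}^{D_x}$ for every variable $x$. The \emph{weight} of an event and the \emph{load} of a variable are
\[
P_A(y):=\sum_{\alpha}\;\prod_{x\in\vbl(A)}y_{x,\alpha(x)},\qquad L_x(y):=\sum_{A:\;x\in\vbl(A)}P_A(y),
\]
where $\alpha$ ranges over the assignments on which $A$ occurs. After normalizing the vectors $y_x$, the weight is a probability, so both quantities can be evaluated in polynomial time. The loads are polynomials with non-negative coefficients, and each monomial contains at most one weight of each variable.

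For a finite set $D$ and $w\in[0,1)^D$, put
\[
\sigma(w):=\sum_a w_a-1,\qquad \psi(w):=\sum_a w_a(1-w_a),\qquad f_t(w):=2t\,\sigma(w)-t^2\psi(w).
\]
The \emph{capacity} of $w$ is
\[
K(w):=\max_{0\le t\le3}f_t(w).
\]
It equals $\sigma(w)^2/\psi(w)$ when $0<\sigma(w)\le3\psi(w)$. Replacing $w_a$ by zero adds $t\,w_a\,(t(1-w_a)-2)$ to $f_t(w)$. These remarks give the following.

\begin{observation}\label{obscap}
We have $0\le K(w)\le6|D|$. Suppose that $K(w)>0$. Then $\sigma(w)\ge K(w)/6$, the vector $w$ has at least two non-zero entries, and the maximum is attained at
\[
t(w):=\min\{3,\;\sigma(w)/\psi(w)\}\;\ge\;\frac{K(w)}{2|D|}.
\]
Replacing $w_a$ by zero lowers $K$ by at most $6w_a$, and does not lower it if $t(w)(1-w_a)\ge2$.
\end{observation}

Call a variable $x$ \emph{set} to $a$ if $y_x$ is the indicator vector of $a$, and \emph{open} if $y_x\in[0,1)^{D_x}$. A \emph{state} is a weighting in which every variable is set or open, such that
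\begin{enumerate}
\item[(i)] no event all of whose variables are set occurs, and
\item[(ii)] every open variable $x$ has a positive \emph{gap} $\gamma_x(y):=K(y_x)-6L_x(y)$.
\end{enumerate}
A state without open variables is thus a solution. The \emph{potential} of a state is
\[
\Phi(y):=\sum_{x\text{ open}}\frac1{\gamma_x(y)}.
\]
We fix the parameters $B:=8000n^3$ and $\tau:=1/(24M^2B)$.

\begin{lemma}\label{leminit}
Under condition (\ref{eqcrit}), a state with $\Phi\le B/2$ can be computed in polynomial time.
\end{lemma}

\begin{proof}
Replace each $\lambda_x$ by $\max\{\lambda_x,1/(20n)\}$. The left-hand side of (\ref{eqcrit}) grows by a factor of at most $e^{1/20}<16/15$. So the weighting $y_x:=(1+\lambda_x)z_x$ has $L_x(y)\le\lambda_x^2/15$ for every $x$.

If a variable has a value of weight at least one, set it to such a value. This only decreases weights and loads. An event violating (i) would have weight one, which exceeds every load. For an open variable we have $\sigma(y_x)=\lambda_x$ and $\psi(y_x)\le2$, so the choice $t=\lambda_x/2$ shows that $K(y_x)\ge\lambda_x^2/2$. Hence $\gamma_x\ge\lambda_x^2/10\ge1/(4000n^2)$.
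\end{proof}

A value $a$ of an open variable $x$ is \emph{live} if $y_{x,a}>0$. A live value is \emph{idle} if $t(y_x)(1-y_{x,a})\ge2$. It is \emph{forbidden} if some event has $x$ as its only open variable and would occur if $x$ were set to $a$.

\begin{center}
\begin{minipage}{0.88\textwidth}
\hrule\smallskip
\begin{tabbing}
\qquad\=\qquad\=\qquad\=\kill
\textbf{function} solve$(\mathcal{A},\lambda)$\\
\> $y\leftarrow$ the state of Lemma \ref{leminit};\\
\> \textbf{while} some variable is open \textbf{do}\\
\>\> \textbf{if} a live value $(x,a)$ is idle, is forbidden or has $y_{x,a}<\tau$ \textbf{then}\\
\>\>\> $y_{x,a}\leftarrow0$;\\
\>\> \textbf{else if} a live value $(x,a)$ has $y_{x,a}>1-\tau$ \textbf{then}\\
\>\>\> set $x$ to $a$;\\
\>\> \textbf{else} $y\leftarrow\mathrm{descend}(y)$;\\
\> \textbf{return} the values to which the variables are set;
\end{tabbing}
\hrule\smallskip
\centering\emph{Algorithm 2.1: the deterministic solver}
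\end{minipage}
\end{center}

Call a state \emph{clean} if it has an open variable, no live value is idle, and all live weights lie in $[\tau,1-\tau]$. The procedure descend is only called on clean states. It is supplied by the next lemma.

\begin{lemma}\label{lemdescend}
There is an absolute constant $c$ with the following property. Given a clean state $y$ with $\Phi(y)\le B$, we can compute in polynomial time a state $y'$ with $\Phi(y')\le\Phi(y)-M^{-c}$. It has the same set variables and the same live values as $y$, and its weights have $O(\log M)$ bits.
\end{lemma}

We postpone the proof and first check that nothing else is needed.

\begin{lemma}\label{lemcorrect}
Throughout Algorithm 2.1, $y$ is a state with $\Phi(y)\le B$. The algorithm returns a solution in polynomial time.
\end{lemma}

\begin{proof}
Consider a step that starts from a state with $\Phi\le B$, so that all gaps are at least $1/B$.

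Discarding a value increases no load. If the value is idle, no capacity decreases. If $(x,a)$ is forbidden, then $L_x$ decreases by at least $y_{x,a}$ while $K(y_x)$ decreases by at most $6y_{x,a}$. So in these two cases no gap decreases. If $y_{x,a}<\tau$, then a gap decreases by at most $6\tau$.

Setting $x$ to $a$ preserves (i), because $a$ is not forbidden. It multiplies each load by at most $1/(1-\tau)\le1+2\tau$. The load of an open variable is at most $M$ by (ii) and Observation \ref{obscap}, so each remaining gap decreases by at most $12M\tau$.

In all these cases, each remaining gap retains at least a fraction $1-12MB\tau=1-1/(2M)$ of its size. There are at most $M$ such steps in total, $(1-1/(2M))^M\ge1/2$, and descend lowers the potential. By induction, $y$ is always a state and $\Phi$ never exceeds twice its initial value.

Finally, descend is called at most $BM^c$ times in a row, so the number of steps is polynomial. The weights always have polynomial bit length.
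\end{proof}

It remains to prove Lemma \ref{lemdescend}.

\section{Capacities and their curvature}\label{seccap}

In this section we look at a single open variable of a clean state. Let $w\in[\tau,1-\tau]^s$ be the vector of its live weights, so that $s\ge2$, and write $t:=t(w)$. The function $K$ is not twice differentiable everywhere, so we replace it near $w$ by
\[
\tilde K(v):=\begin{cases}\sigma(v)^2/\psi(v)&\text{if }t\le5/2,\\ f_t(v)&\text{if }t>5/2.\end{cases}
\]
Here $t$ stays fixed while $v$ varies. We have $\tilde K(w)=K(w)$. In the first case $\tilde K(v)=K(v)$ as long as $0<\sigma(v)\le3\psi(v)$, and in the second case $\tilde K\le K$ everywhere.

We differentiate with respect to the logarithms of the weights. Let $g$ and $H$ be the gradient and the Hessian at $u=0$ of the function
\[
u\mapsto\tilde K(w_1e^{u_1},\dots,w_se^{u_s}).
\]
The capacity was chosen for the sake of the following inequality. The variable has $s$ weights and one gap, and the lemma says that a certain trace is smaller than the difference $s-1$.

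\begin{lemma}\label{lemtrace}
All eigenvalues of $H$ are at least $2t^2\tau^2$, and
\[
\sum_{a=1}^s g_a\,(H^{-1})_{aa}\;\le\;s-1-\frac{t^3\tau^2}{360\,s}.
\]
\end{lemma}

\begin{proof}
Put
\[
\nu_a:=1-\frac t2+2tw_a,\qquad b_a:=2tw_a\nu_a,\qquad\theta_a:=\frac{tw_a}{\nu_a}.
\]
As $a$ is not idle and $t\le3$, we have $tw_a<\nu_a<6$. Therefore $b_a\ge2t^2\tau^2$ and $t\tau/6\le\theta_a<1$. In both cases, $\partial\tilde K/\partial v_a=2t-t^2(1-2w_a)$ at $w$, which gives
\[
g_a=b_a(1-\theta_a).
\]

Suppose first that $t>5/2$. Then $H=\diag(g_a+2t^2w_a^2)=\diag(b)$, and
\[
1-\theta_a=\frac12-\frac{t-2}{4\nu_a}\le\frac12-\frac1{48}.
\]
Since $s\ge2$, the sum in the lemma is at most $s-1-1/24$, which is enough.

Now let $t\le5/2$. We write $\sigma$ and $\psi$ for their values at $w$, so that $\sigma=t\psi$. At $w$,
\[
\frac{\partial^2\tilde K}{\partial v_a\partial v_{a'}}=2t^2\,[a=a']+\frac2\psi\,(1-t+2tw_a)(1-t+2tw_{a'}).
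\]
Hence
\[
H=\diag(b)+\frac2\psi\,\xi\xi^{\mathsf T},\qquad\text{where }\xi_a:=w_a(\nu_a-t/2).
\]
This proves the bound on the eigenvalues. Define
\[
\rho_a:=\frac{2t\,\xi_a^2}{b_a}=w_a\nu_a-tw_a+\frac t4\theta_a,\qquad Q:=\sigma+\sum_a\rho_a>0.
\]
The Sherman--Morrison formula gives $(H^{-1})_{aa}=(1-\rho_a/Q)/b_a$. With the abbreviations
\[
Y:=\sum_aw_a,\qquad S:=\sum_aw_a^2,\qquad E:=\sum_a\theta_a,\qquad R:=\sum_aw_a\theta_a,
\]
we obtain
\begin{equation}\label{eqdeficit}
s-1-\sum_ag_a(H^{-1})_{aa}\;=\;\frac1Q\Big(QE-\sigma-\sum_a\rho_a\theta_a\Big).
\end{equation}
From $\sigma=t(Y-S)$ and $\theta_a\nu_a=tw_a$ we get the three identities
\begin{align*}
Q&=\Big(1-\frac t2\Big)Y+tS+\frac t4E,\\
\sigma+\sum_a\rho_a\theta_a&=tY-tR+\frac t4\sum_a\theta_a^2,\\
\Big(1-\frac t2\Big)E&=tY-2tR.
\end{align*}
Substituting them shows that the right-hand side of (\ref{eqdeficit}) equals
\[
\frac tQ\bigg[(Y-1)(Y-R)\;+\;(SE-YR)\;+\;\frac14\Big(E^2-\sum_a\theta_a^2\Big)\bigg].
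\]
The first term in the bracket is non-negative, since $Y>1$ and all $\theta_a<1$. The second is
\[
SE-YR=t\sum_{a<a'}w_aw_{a'}(w_a-w_{a'})\Big(\frac1{\nu_{a'}}-\frac1{\nu_a}\Big)\ge0,
\]
since $\nu_a$ increases with $w_a$. The third is at least $\theta_1\theta_2/2\ge t^2\tau^2/72$. Finally, $Q\le5s$ by the first identity, and the claim follows.
\end{proof}

\section{Counting dimensions and finding a descent}\label{secdesc}

Fix a clean state $y$ with $\Phi(y)\le B$. In this section, \emph{polynomial} refers to a fixed polynomial in $M$. By Observation \ref{obscap}, the numbers $\gamma_x$, $\sigma(y_x)$, $\psi(y_x)$ and $t(y_x)$ of an open variable, as well as their reciprocals, are polynomially bounded.

Let $u$ have one coordinate for each live value, and let $y(u)$ arise from $y$ by multiplying each live weight $y_{x,a}$ by $e^{u_{x,a}}$. For an open variable $x$, let $\tilde K_x$, $s_x$, $g_x$ and $H_x$ be the objects of Section \ref{seccap}. Put
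\[
\tilde\gamma_x(u):=\tilde K_x(y_x(u))-6L_x(y(u)),\qquad\tilde\Phi(u):=\sum_{x\text{ open}}\frac1{\tilde\gamma_x(u)},
\]
so that $\tilde\Phi(0)=\Phi(y)$.

\begin{lemma}\label{lemnomin}
There is an inverse polynomial $\eta\le1$ such that, at $u=0$, either some partial derivative of $\tilde\Phi$ exceeds $\eta$ or the Hessian of $\tilde\Phi$ has an eigenvalue of at most $-\eta$.
\end{lemma}

\begin{proof}
Let $\omega_x:=\gamma_x(y)^{-2}$ and define, with sums over the open variables,
\[
\mathcal{L}(u):=6\sum_x\omega_xL_x(y(u)),\qquad\mathcal{K}(u):=\sum_x\omega_x\tilde K_x(y_x(u)).
\]
All derivatives below are taken at $u=0$. Let $G$ and $J$ be the Hessians of $\mathcal{L}$ and $\mathcal{K}$. The chain rule gives
\begin{equation}\label{eqchain}
\nabla\tilde\Phi=\nabla\mathcal{L}-\nabla\mathcal{K},\qquad
\nabla^2\tilde\Phi=G-J+2\sum_x\gamma_x^{-3}\,\nabla\tilde\gamma_x\nabla\tilde\gamma_x^{\mathsf T}.
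\end{equation}

The matrix $J$ is block diagonal, with blocks $\omega_xH_x$. Put $N:=\sum_x(s_x-1)$, so that $1\le N\le M$. By Lemma \ref{lemtrace}, there is an inverse polynomial $\delta\le1$ such that all eigenvalues of $J$ are at least $\delta$ and
\begin{equation}\label{eqJ}
\sum_i(J^{-1})_{ii}\,\partial_i\mathcal{K}\;=\;\sum_x\sum_a g_{x,a}(H_x^{-1})_{aa}\;\le\;N-\delta.
\end{equation}
Here $i$ ranges over all live values.

Next consider $G$. We can write $\mathcal{L}(u)=\sum_Ic_I\exp(\sum_{i\in I}u_i)$ with $c_I\ge0$, where each set $I$ contains at most one live value of each variable. Thus
\[
G=\sum_Ic_I\mathbf{1}_I\mathbf{1}_I^{\mathsf T}.
\]
This matrix is positive semidefinite. Its entry for two different values of the same variable is zero, and $G_{ii}=\partial_i\mathcal{L}$.

Let $\eta:=\delta^2/(2M)$, and suppose that no partial derivative of $\tilde\Phi$ exceeds $\eta$. Since $J^{-1}$ is block diagonal and $0<(J^{-1})_{ii}\le1/\delta$, (\ref{eqchain}) and (\ref{eqJ}) give
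\begin{equation}\label{eqtr}
\tr(J^{-1}G)=\sum_i(J^{-1})_{ii}\,\partial_i\mathcal{L}\;\le\;N-\delta+\frac{M\eta}{\delta}\;=\;N-\frac\delta2.
\end{equation}

Let $T$ be the space of vectors orthogonal to all the gradients $\nabla\tilde\gamma_x$. There are $\sum_xs_x$ coordinates and one equation for each open variable, so $\dim T\ge N$. Choose a basis $h_1,h_2,\dots$ of the whole space which is orthonormal for the inner product defined by $J$ and whose first $N$ vectors lie in $T$. The numbers $h_j^{\mathsf T}Gh_j$ are non-negative and add up to $\tr(J^{-1}G)$. By (\ref{eqtr}), some $h\in\{h_1,\dots,h_N\}$ has
\[
h^{\mathsf T}Gh\le1-\frac{\delta}{2M}.
\]
As $h\in T$ and $h^{\mathsf T}Jh=1$, (\ref{eqchain}) yields $h^{\mathsf T}\nabla^2\tilde\Phi\,h\le-\delta/(2M)$. Together with $\|h\|^2\le1/\delta$, this shows that $\nabla^2\tilde\Phi$ has an eigenvalue of at most $-\eta$.
\end{proof}

What is left is to turn this direction into a step of sufficient length.

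\begin{proof}[Proof of Lemma \ref{lemdescend}]
Let $x$ be open. A partial derivative of $L_x(y(u))$ of any order is the sum of some of its monomials, so it lies between $0$ and $Me^{\|u\|_1}$. The function $\tilde K_x$ is either a polynomial or the quotient $\sigma^2/\psi$. In the latter case $\sigma$, $\psi$ and $3\psi-\sigma\ge\psi/2$ are all at least inverse polynomial at $u=0$. Also, every gap is at least $1/B$ and every live weight is at most $1-\tau$.

Hence there is a polynomial $C\ge1$ such that the following hold on the ball $\|u\|\le2/C$. The live weights of $y(u)$ lie in $(0,1)$. For every open $x$,
\[
\gamma_x(y(u))\ge\tilde\gamma_x(u)\ge\frac1{2B}.
\]
The first three derivatives of $\tilde\Phi$ along any unit vector have absolute value at most $C$. In particular, $y(u)$ is a state and $\Phi(y(u))\le\tilde\Phi(u)$.

The gradient and the Hessian of $\tilde\Phi$ at $0$ are rational and can be computed exactly. Indeed, the first and second derivatives of a load are signed sums of its values with at most two weights replaced by zero.

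If some partial derivative exceeds $\eta$, decrease that coordinate by $\eta/C$. By Taylor's theorem, $\tilde\Phi$ drops by at least $\eta^2/(2C)$.

Otherwise $\nabla^2\tilde\Phi+(\eta/2)\mathrm{Id}$ is not positive semidefinite, by Lemma \ref{lemnomin}. Symmetric Gaussian elimination finds a vector on which this form is negative. Choose its sign so that the derivative of $\tilde\Phi$ along it is not positive, and move a distance $\eta/C$ in that direction. Then $\tilde\Phi$ drops by at least
\[
\frac{\eta^3}{4C^2}-\frac{\eta^3}{6C^2}=\frac{\eta^3}{12C^2}.
\]

In both cases the gain is at least $\eta^3/(12C^2)$, and an error of $\eta^3/(24C^3)$ in $u$ loses at most half of that. So it suffices to compute the new weights to $O(\log M)$ bits.
\end{proof}

With Lemma \ref{lemcorrect}, Theorems \ref{thmmain} and \ref{thmsat} are now proved.

\section{A variant for the optimal criterion}\label{secshearer}

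We turn to Theorem \ref{thmshearer}. As in \cite{Mos09,MT10}, we look for a table of values on which the resampling algorithm stops quickly. Those papers exclude long runs by a union bound over the whole instance, which requires witnesses of size about $\log m$. We exclude them by Theorem \ref{thmmain}, so that the size of a witness depends only on local parameters. The witnesses are the collectible witness DAGs of Haeupler and Harris \cite{HH17}, which we describe in the language of heaps. The link between resampling and Shearer's criterion is due to Kolipaka and Szegedy \cite{KS11}.

A \emph{heap} is a word over the alphabet $\mathcal{A}$, taken up to exchanges of adjacent letters with disjoint variables. It is a \emph{pyramid with top $A$} if every word representing it ends in $A$. We write $q^W$ for the product of $q_A$ over the letters of a heap $W$. Viennot's inversion lemma \cite{Vie86} gives the identity of formal power series
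\begin{equation}\label{eqheap}
\mu_A(q):=\sum_{W\text{ pyramid with top }A}q^W\;=\;-q_A\frac{\partial}{\partial q_A}\log Z(q).
\end{equation}
If $q$ satisfies Shearer's criterion, then $Z$ has no zero in the closed polydisc with radii $q$ \cite[Theorem 2.10]{SS05}, so that (\ref{eqheap}) converges at $q$.

\begin{lemma}\label{lempyr}
Let $\beta>0$ and suppose that $(1+\beta)q$ satisfies Shearer's criterion. Then $\mu_A(q)\le1/\beta$. Moreover, the sum of $q^W$ over all pyramids $W$ that have at most $\ell$ letters and contain the letter $A$ is at most $\ell/\beta$.
\end{lemma}

\begin{proof}
The polynomial $Z$ is affine in $q_A$. Multiplying only this coordinate by $1+\beta$ therefore changes its value to $Z(q)(1-\beta\mu_A(q))$. This is positive, which proves the first claim.

Now fix a multiset of letters. Comparing coefficients in (\ref{eqheap}) shows that the number of pyramids with these letters and with top $A$ is proportional, as $A$ varies, to the multiplicity of $A$. So if the multiset contains $A$ and has size at most $\ell$, then at least a fraction $1/\ell$ of its pyramids have top $A$. The second claim follows from the first.
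\end{proof}

Let $r$ be a positive integer. A \emph{table} has an entry $(x,j)$ with a value in $D_x$ for each variable $x$ and each $0\le j<2r$. The \emph{resampling algorithm} starts with the entries $(x,0)$. As long as some event occurs, it picks one and advances each of its variables to the next entry.

A heap is \emph{consistent} with a table if each of its letters $A$ occurs on the entries $(x,j)$, $x\in\vbl(A)$, where $j$ is the number of earlier letters containing $x$. This does not depend on the representing word, and different letters refer to different entries. A \emph{witness} is a heap $W$ with at least $r$ and fewer than $2r$ letters such that $WA$ is a pyramid for some event $A$.

\begin{lemma}\label{lemrange}
If no witness is consistent with a table, then the resampling algorithm finds a solution within $mr$ steps.
\end{lemma}

\begin{proof}
Let $A_1,A_2,\dots$ be the events picked. For an event $A$, let $U_j(A)$ be the set of all $i$ for which there are indices $i=i_1<\dots<i_l\le j$ such that consecutive members of $A_{i_1},\dots,A_{i_l},A$ share a variable. Let $W$ be the subword of $A_1\cdots A_j$ indexed by $U_j(A)$.

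Every letter of $W$ shares a variable with a later letter of $WA$, so $WA$ is a pyramid. Along with any $i$, the set $U_j(A)$ contains all earlier steps that advanced a variable of $A_i$. So $W$ is consistent with the table. It follows that $|U_j(A)|$ never lies in the range $[r,2r-1]$. On the other hand,
\[
U_j(A)\subseteq U_{j-1}(A)\cup U_{j-1}(A_j)\cup\{j\}.
\]
By induction on $j$, we get $|U_j(A)|<r$ for all $j$ and $A$. Since $U_j(A)$ contains every step that advanced a variable of $A$, the table is never exhausted and each event is picked fewer than $r$ times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmshearer}]
We form a new instance. Its variables are the entries of the table, where $(x,j)$ is distributed like $x$. For each witness $W$, it has the event that $W$ is consistent with the table. Such an event has at most $2rk$ variables. Under any product distribution, its probability is a product of probabilities of original events. It can therefore be computed efficiently, and under the given distribution it is at most $p^W$.

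Put $q:=(1+\varepsilon/2)p$. Then $(1+\varepsilon/3)q\le(1+\varepsilon)p$, so Lemma \ref{lempyr} applies with $\beta=\varepsilon/3$. If $W$ is a witness and $WA$ is a pyramid, then
\[
p^W\le\frac{(1+\varepsilon/2)^{-r}}{p_{\min}}\,q^{WA},
\]
and $WA$ determines $W$. A witness that refers to the entry $(x,j)$ has among its letters one of the at most $d$ events containing $x$. So the new events involving any one entry have total probability at most
\[
\pi:=\frac{6dr}{\varepsilon\,p_{\min}}\,(1+\varepsilon/2)^{-r}.
\]
With $\lambda=1/(2rk)$ for all entries, condition (\ref{eqcrit}) holds as soon as $e\pi\le1/(64r^2k^2)$. This is true for an $r$ of the order stated in the theorem.

It remains to list the witnesses. Lemma \ref{lempyr} with all $q_A=1/(2ed)$ and $\beta=1$ shows that there are at most $m(2ed)^\ell$ pyramids with $\ell$ letters. Deleting the first letter of a pyramid with at least two letters leaves a pyramid. We can thus generate all pyramids with up to $2r$ letters by repeatedly prefixing a letter and removing duplicates. This takes time $(2d)^{O(r)}$ times a polynomial.

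Theorem \ref{thmmain} now yields a table with which no witness is consistent, in time polynomial in the size of the new instance. By Lemma \ref{lemrange}, the resampling algorithm turns this table into a solution.
\end{proof}

\end{document}
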